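\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\newcommand{\bG}{\mathbf G}
\newcommand{\g}{\mathfrak g}
\newcommand{\Prob}{\mathbb P}

\begin{document}
\title{Word measures and character bounds for compact $p$-adic groups of large rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Let $w$ be a non-trivial reduced word of length $\ell$ in $r$ letters, and let $G$ be a compact group. The {\bf word measure} $\nu_w$ is the law of $w(g_1,\dots,g_r)$, where the $g_i$ are independent and Haar distributed. Its $t$-th convolution power belongs to the word $w^{*t}$, the product of $t$ copies of $w$ in disjoint sets of letters. A conjugation-invariant probability measure $\nu$ on $G$ is determined by the numbers
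$$\widehat\nu(\chi)=\frac1{\chi(1)}\int_G\chi\,d\nu,\qquad \chi\in\Irr(G).$$

If $w$ is the commutator, then $\widehat\nu_w(\chi)=\chi(1)^{-2}$. The Fourier series of $\nu_w^{*t}$ at the identity is then the value at $2t-2$ of
$$\zeta_G(s)=\sum_{\chi\in\Irr(G)}\chi(1)^{-s},$$
the function whose rationality for $p$-adic analytic groups was proved by Jaikin-Zapirain \cite{Ja}. For compact open subgroups of semisimple $p$-adic groups, Aizenbud and Avni \cite{AA} bounded its abscissa of convergence independently of the group. They did so by showing that a product of boundedly many commutators defines an {\bf (FRS)} morphism, that is, a flat morphism whose geometric fibres are reduced and have rational singularities. Our main result says that every word has this property.

\begin{theorem}\label{main}
Let $\bG$ be a semisimple algebraic group over a field of characteristic zero, and let $w\neq1$ have length $\ell$. The morphism $w^{*t}\colon\bG^{rt}\to\bG$ is {\rm(FRS)} in each of the following cases:

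1. $t\ge 10^4\ell^3$;

2. $t\ge 800\,\ell$, and all geometric simple factors of $\bG$ have rank at least $24\ell$;

3. $t>14\,\ell\dim\mathbf H$ for every geometric simple factor $\mathbf H$ of $\bG$.
\end{theorem}

The second bound is optimal up to the constant. Indeed, if $2\ell$ divides $n$, the solutions of $x^\ell=1$ in $\SL_n$ include a conjugacy class of codimension $n^2/\ell-1$, so $(x^\ell)^{*t}$ is not flat for $t<\ell$.

\begin{corollary}\label{cor}
Let $G$ be a compact open subgroup of $\bG(F)$, where $\bG$ is semisimple over a finite extension $F$ of $\mathbb Q_p$, or let $G$ be a compact connected semisimple Lie group. For $t$ as in Theorem \ref{main}, the measure $\nu_w^{*t}$ has a continuous density. Moreover, there is a constant $C=C(G,w)$ such that
$$|\widehat\nu_w(\chi)|\le C\,\chi(1)^{-1/t}\qquad\text{for all }\chi\in\Irr(G).$$
\end{corollary}

The same method bounds individual character values, which are the coefficients of the second series $\sum_\chi\chi(g)\chi(1)^{-s}$ studied in \cite{Ja}. The {\bf support} $\supp(g)$ of a matrix $g$ is the least rank of $g-\lambda$, where $\lambda$ runs over the algebraic closure of the ground field.

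\begin{theorem}\label{values}
There is an absolute constant $c>0$ with the following property. Let $p>2$, let $F$ be a finite extension of $\mathbb Q_p$, let $G$ be a compact open subgroup of $\SL_n(F)$ and let $g\in G$. Then there is a constant $C=C(G,g)$ such that
$$|\chi(g)|\le C\,\chi(1)^{1-c\,\supp(g)/n}\qquad\text{for all }\chi\in\Irr(G).$$
\end{theorem}

This is also optimal up to the value of $c$. Let $O$ be the valuation ring of $F$, with uniformizer $\pi$ and residue field of order $q$, and let $n\ge3$. The permutation character of $\SL_n(O)$ on $\mathbb P^{n-1}(O/\pi^m)$ has at most $m+1$ constituents and degree at most $2q^{m(n-1)}$. If $\supp(g)<n/2$, its value at $g$ is at least $q^{m(n-1-\supp(g))}$.

For finite simple groups, the counterpart of Corollary \ref{cor} is due to Larsen, Shalev and Tiep \cite{LST}, with $t=O(\ell^4)$, and that of Theorem \ref{values} to Larsen and Tiep \cite{LT}. Avni, Glazer and Larsen \cite{AGL} proved that a convolution power of $\nu_w$, independent of $n$, has bounded density on $\mathrm{SU}_n$. Glazer and Hendel \cite{GH} began the study of the (FRS) property for general words. Their bounds are independent of the group for word maps on Lie algebras and for $w^{*t}$ near the identity, but depend on $\bG$ for the whole morphism. We know of no earlier rank-independent bound for the whole morphism and an arbitrary word. For the commutator our constants are much worse than those of \cite{AA,Bu}, and we do not determine the abscissa of $\zeta_G$. We also do not know whether $\ell^3$ can be replaced by $\ell$ in all ranks.

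The proof applies the orbit correspondence of \cite{Ho,Ja} to all congruence subgroups at once. This bounds $|\widehat\nu(\chi)|$ by the probability that a random element nearly commutes with a certain matrix. We estimate this probability by following vectors through the letters of the word. Over finite fields such trajectory arguments are due to Larsen and Shalev \cite{LS} (see also \cite{LST,EJ}). Here we have to keep track of the $p$-adic distance between a trajectory and the vectors already seen, and to work at many scales simultaneously.

Section \ref{orbits} contains the reduction to matrices and Section \ref{tests} the tools from linear algebra. In Section \ref{classical} we treat classical groups of large rank, and in Section \ref{bounded} we give an estimate that depends on the dimension. Theorem \ref{values} is proved in Section \ref{pointwise}, and Theorem \ref{main} and Corollary \ref{cor} in Section \ref{general}.

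We keep the symbols $F,O,\pi,q$, and put $V=F^n$, $L=O^n$ and $M=\mathrm M_n(O)$. A bar denotes reduction modulo $\pi$; for a subspace $R\le V$, $\overline R$ is the image of $R\cap L$. Angle brackets around a list of vectors denote their span, and $\|\ \|$ is the maximum norm. For real $k$ we read $\pi^kL$ as $\pi^{\lceil k\rceil}L$. The letter $C$ stands for constants that may depend on $G$, on the word $w$ and on the element $g$ of Theorem \ref{values}, but on nothing else.

\section{Characters and coadjoint orbits}\label{orbits}
In Sections \ref{orbits}--\ref{pointwise} we assume that $p>2$, that $\bG\le\GL_n$ is a semisimple group over $F$ with Lie algebra $\g$, and that $G$ is an open subgroup of $\bG(F)\cap\GL_n(O)$. Put $\Lambda=\g\cap M$, and let $\Lambda^*\subset\g$ be its dual lattice for the trace form. Fix $j_0\ge1$ so large that the following hold.
\begin{itemize}
\item $\Lambda^*\subseteq\pi^{-j_0}M$.
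\item For $j\ge j_0$, the set $G_j=\exp(\pi^j\Lambda)\subseteq1+\pi^jM$ is an open normal subgroup of $G$, and it is a uniform pro-$p$ group with $[G_j,G_j]\le G_j^{p^2}$.
\item $\|\exp A-\exp A'-(A-A')\|<\|A-A'\|$ for distinct $A,A'\in\pi^{j_0}M$.
\end{itemize}
Let $\psi$ be a character of $F$ that is trivial on $O$ but not on $\pi^{-1}O$. The characters of $\pi^j\Lambda$ are the maps $\omega_X(A)=\psi(\tr XA)$, with $X\in\g/\pi^{-j}\Lambda^*$.

\begin{theorem}[\cite{Ho}, {\cite[Theorem 2.1 of the preprint]{Ja}}]
For $j\ge j_0$, the irreducible characters of $G_j$ are in bijection with the $G_j$-orbits $\Omega$ of characters of $\pi^j\Lambda$. The character attached to $\Omega$ is
$$\exp A\mapsto|\Omega|^{-1/2}\sum_{\omega\in\Omega}\omega(A).$$
\end{theorem}

Let $\theta_j(X)$ be the character attached to the orbit of $\omega_X$. Since $\exp$ preserves Haar measures, the formula shows that $\theta_{j+1}(X)$ occurs in the restriction of $\theta_j(X)$. We say that $\chi\in\Irr(G)$ {\bf lies over} $X$ if its restriction to $G_{j_0}$ contains $\theta_{j_0}(X)$. Every $\chi$ lies over some $X\in\g$. For any matrix $X$ define
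$$S_X=\{x\in G\mid xX-Xx\in\pi^j[M,X]+\pi^{-j-j_0}M\ \text{ for all }j\ge j_0\}.$$
This set does not change when a scalar is added to $X$.

\begin{proposition}\label{key}
Let $\nu$ be a conjugation-invariant probability measure on $G$. If $\chi$ lies over $X$, then $|\widehat\nu(\chi)|\le\nu(S_X)$.
\end{proposition}
\begin{proof}
Let $\rho$ be a unitary representation with character $\chi$, and let $\Pi_j$ be the projection onto its $\theta_j(X)$-isotypic part. Since $\Pi_j$ commutes with $\rho(G_j)$, the $\Pi_j$ commute with each other, and $\Pi_j=1$ for large $j$. The image of $\Pi_j\cdots\Pi_{j_0}$ is a $\theta_j(X)$-isotypic $G_j$-module. If it is non-zero, it contains $\theta_{j+1}(X)$. By induction, the orthogonal projection $\Pi=\prod_{j\ge j_0}\Pi_j$ is non-zero.

By Schur's lemma $\int\rho\,d\nu$ is the scalar $\widehat\nu(\chi)$, so
$$\widehat\nu(\chi)\tr\Pi=\int_G\tr(\Pi\rho(x)\Pi)\,d\nu(x).$$
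The integrand has absolute value at most $\tr\Pi$. If it is non-zero at $x$, then $\Pi_j\rho(x)\Pi_j\ne0$ for all $j$, and so $x$ fixes every $\theta_j(X)$. Thus for each $j$ there is $h\in G_j$ with $(hx)X(hx)^{-1}-X\in\pi^{-j}\Lambda^*$. Multiplying on the right by $hx\in x+\pi^jM$, we see that $x\in S_X$.
\end{proof}

Let $\mathcal X\subset\g$ be a set of representatives for $\g/\pi^{-j_0}\Lambda^*$.

\begin{corollary}\label{sum}
If $\sum_{X\in\mathcal X}\nu(S_X)^t<\infty$, then $\nu^{*t}$ has a continuous density.
\end{corollary}
\begin{proof}
Let $\theta\in\Irr(G_{j_0})$ correspond to the orbit $\Omega$. The degrees of the characters of $G$ over $\theta$ add up to at most $|G:G_{j_0}|\,\theta(1)$, and $\theta(1)^2=|\Omega|$. Therefore
$$\sum_\chi\chi(1)^2|\widehat\nu(\chi)|^t\le|G:G_{j_0}|^2\sum_{X\in\mathcal X}\nu(S_X)^t,$$
and the Fourier series of $\nu^{*t}$ converges uniformly.
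\end{proof}

For $Y\in\mathrm M_n(F)$ let $\kappa(Y)$ be the length of the $O$-module $(L+YL)/L$. Put
$$\phi(X)=\min_{\lambda\in F}\kappa(X-\lambda).$$

\begin{lemma}\label{count}
The set $\{X\in\g\mid\phi(X)\le f\}$ meets at most $Cq^{2nf}$ cosets of $\pi^{-j_0}\Lambda^*$. If $\chi$ lies over $X$, then $\chi(1)\le Cq^{n\phi(X)}$.
\end{lemma}
\begin{proof}
There are at most $q^{nf}$ lattices $L'\supseteq L$ with $L'/L$ of length $f$, and each admits $q^{nf}$ homomorphisms $L\to L'/L$. So the matrices $Y$ with $\kappa(Y)\le f$ lie in at most $q^{2nf}$ cosets of $M$. If $Y=X-\lambda$, then $X=Y-n^{-1}\tr Y$, and the first claim follows. As $\phi$ is invariant under $G$, the orbit of $\omega_X$ has at most $Cq^{2n\phi(X)}$ elements. This gives the second claim.
\end{proof}

\section{Test vectors}\label{tests}
The {\bf depth} of $z\in L$ with respect to a subspace $R\le V$ is
$$\dep(z,R)=\sup\{k\in\mathbb Z\mid z\in R+\pi^kL\}.$$
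For $z_1,\dots,z_m\in L$, the sum $\sum_i\dep(z_i,R+\langle z_1,\dots,z_{i-1}\rangle)$ is the valuation of $z_1\wedge\dots\wedge z_m$ in $\bigwedge^m(L/(R\cap L))$. In particular it does not depend on the order of the vectors, and so
\begin{equation}\label{swap}
\dep(z,R+Fy)\le\dep(z,R)+\dep(y,R+Fz).
\end{equation}

Every matrix $Y$ has a Smith form: there are bases $(e_i)$ and $(f_i)$ of $L$ with
$$Ye_i=\pi^{-\sigma_i}f_i,\qquad\sigma_1\ge\dots\ge\sigma_n\ge-\infty.$$
Write $\sigma^+=\max(\sigma,0)$, so that $\kappa(Y)=\sum\sigma_i^+$. Given $X\in\g$, choose $Y=X-\lambda$, with $\lambda\in F$, for which $\sigma^+_{\lceil n/2\rceil}$ is as small as possible. From now on $e_i$, $f_i$ and $\sigma_i$ refer to this $Y$, and $U_d=\langle f_1,\dots,f_d\rangle$. Since the $\sigma_i$ decrease, for positive integers $b,m$ with $bm\le n$ we have
\begin{equation}\label{avg}
\sum_{i=0}^{m-1}\sigma^+_{bi+1}\ge\frac1b\sum_{i=1}^{bm}\sigma_i^+\ge\frac mn\,\kappa(Y)\ge\frac mn\,\phi(X).
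\end{equation}

\begin{lemma}\label{test}
Let $n\ge4$, let $W\le V$ have dimension $d<n/6$, and suppose that $\sigma_{d+1}\ge1$. Then there are $v,u\in L$ and $P\in\mathrm M_n(F)$ such that $\dep(v,W)=\dep(u,W+Fv)=0$ and every $x\in S_X$ satisfies
\begin{equation}\label{eqtest}
xu-Pxv\in U_d+\pi^kL,\qquad k=\tfrac12\sigma_{d+1}-2j_0.
\end{equation}
\end{lemma}
\begin{proof}
Choose $i\le d+1$ with $\bar f_i\notin\overline W$. Put $\sigma=\sigma_i$, $P=\pi^\sigma Y$ and $L_i=Oe_i+\dots+Oe_n$. Then $PL_i\subseteq L$ and $PL\subseteq U_d+L$. Let $\alpha,\beta\colon\overline L_i\to\overline L/\overline W$ be induced by the inclusion and by $P$. The rank of $\alpha$ is at least $n-2d\ge2$.

We claim that $\alpha\bar v$ and $\beta\bar v$ are linearly independent for some $v\in L_i$. Otherwise $\beta\bar v$ is a multiple of $\alpha\bar v$ whenever $\alpha\bar v\ne0$. Comparing two vectors with their sum, we get $\beta=\bar\mu\alpha$ for a single $\mu\in O$. Here $\mu$ is a unit, since $\beta\bar e_i\neq0$. Thus $\beta$ has rank at least $n-2d$, so at least $n-2d$ of $\sigma_i,\dots,\sigma_n$ are equal to $\sigma$. In particular $\sigma_{\lceil n/2\rceil}=\sigma\ge1$. On the other hand, $Y-\mu\pi^{-\sigma}$ maps a direct summand of $L$ of rank $n-2d$ into $\pi^{1-\sigma}L$. So at most $2d<n/2$ of its Smith exponents are $\ge\sigma$. This contradicts the choice of $Y$.

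Take such a $v$ and put $u=Pv$. The two depths are then zero. For $x\in S_X=S_Y$ and $j\ge j_0$ there is $E\in M$ with
$$xu-Pxv\in\pi^j(Eu-PEv)+\pi^{\sigma-j-j_0}L\subseteq U_d+\pi^jL+\pi^{\sigma-j-j_0}L.$$
Now take $j=\max(j_0,\lceil\sigma/2\rceil)$.
\end{proof}

We call $G$ {\bf classical} if $\bG$ is $\SL(V)$, or the symplectic or special orthogonal group of a form $(\ ,\ )$ that is unimodular on $L$. Let $G_D$ be the pointwise stabilizer in $G$ of a subspace $D$.

\begin{lemma}\label{fresh}
Let $G$ be classical, $n\ge4$ and $\dim D\le n/2$. Let $y\in L$ satisfy $\dep(y,D)=0$, and let $h$ be uniformly distributed on a coset $h_0G_D$ in $G$.

1. If $\dim D+\dim R+1\le n/2$, then $\Prob(\dep(hy,R)\ge k)\le Cq^{-kn/2}$ for all $k\ge0$.

2. If $\bG=\SL(V)$, then $hy$ has density at most $C$ with respect to the Haar measure of $L$.
\end{lemma}
\begin{proof}
We may assume that $h_0=1$. We first construct a direct summand $N$ of $L$ and a linear map $a\mapsto A_a$ from $N$ to $\Lambda$ with $A_aD=0$ and $A_ay=a$.

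If $\bG=\SL(V)$, choose linear forms $b,b'\colon L\to O$ and $a'\in L$ such that $b(D)=0$, $b(y)=1$, $b'(D+Fy)=0$ and $b'(a')=1$. Take $N=L$ and
$$A_az=b(z)a-b(a)b'(z)a'.$$
In the other cases write $(z,z')=\epsilon(z',z)$, and choose $b\in L$ with $(D,b)=0$ and $(y,b)=1$. Take $N=L\cap(D+Fy)^\perp$ and
$$A_az=(z,b)a-\epsilon(z,a)b.$$

The elements $\exp(\pi^{j_0}A_a)$ lie in $G_D$. By the choice of $j_0$, the map $a\mapsto\exp(\pi^{j_0}A_a)y$ multiplies distances by exactly $q^{-j_0}$. So the orbit $G_Dy$, on which $hy$ is uniformly distributed, has at least $q^{(k-j_0)\operatorname{rk}N}$ elements modulo $\pi^k$. Only $q^{k\dim R}$ elements of $L/\pi^kL$ come from $R\cap L$, and $\operatorname{rk}N\ge n-\dim D-1$. This proves the first part. If $N=L$, the orbit has measure at least $q^{-j_0n}$, which proves the second.
\end{proof}

We shall reveal independent Haar elements $g_1,\dots,g_r$ of $G$ gradually. A {\bf query} asks for $hz$, where $h$ is one of the $g_i^{\pm1}$ and $z$ is a vector chosen measurably in terms of the earlier answers. At each moment $h$ is known on a subspace $D_h$. It is spanned by the vectors at which $h$ has been queried and by the answers to the queries about $h^{-1}$, and $D_{h^{-1}}=hD_h$. By induction on the number of queries, the following holds conditionally on the answers: the $g_i$ are independent, and each $h$ is uniformly distributed on a coset of $G_{D_h}$.

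We also use the following elementary fact. Let $\xi_1,\dots,\xi_m$ be non-negative random integers revealed in this order, and suppose that each satisfies $\Prob(\xi_i\ge k)\le Cq^{-bk}$ conditionally on the past. Then for fixed $m$ and fixed $0<b'<b$,
\begin{equation}\label{moment}
\mathbb E\,q^{b'(\xi_1+\dots+\xi_m)}\le C,\qquad\text{and hence}\qquad\Prob(\xi_1+\dots+\xi_m\ge k)\le Cq^{-b'k}.
\end{equation}

\section{The classical case}\label{classical}
Throughout this section $G$ is classical and $x=w(g_1,\dots,g_r)$.

\begin{lemma}\label{traj}
Suppose that some queries have been made, and that $W$ is a subspace of dimension $d$ containing all the $D_h$, where $3d+4\ell+3\le n/2$. Suppose that $W$, the vectors $v,u\in L$, the matrix $P$ and a subspace $U$ of dimension at most $d$ are determined by the answers, and that $\dep(u,W+Fv)=0$. Then, conditionally on the answers,
$$\Prob(xu-Pxv\in U+\pi^kL)\le Cq^{-kn/4}.$$
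The event is decided by $2\ell$ further queries, after which all the $D_h$ lie in a subspace of dimension at most $d+4\ell$.
\end{lemma}
\begin{proof}
Write $x=h_\ell\cdots h_1$, where the $h_j$ are the letters of $w$ evaluated at the $g_i$. Put $v_0=v$ and $u_0=u$. We query first $v_j=h_jv_{j-1}$ and then $u_j=h_ju_{j-1}$, for $1\le j\le\ell$. This adds at most $2\ell+2\le4\ell$ vectors to $W$, which gives the last assertion. To each query we attach a random integer $\xi\ge0$.

{\it Step 1. The trajectory of $v$.} Put $R_j=W+\langle v_0,\dots,v_j\rangle$. Just before $v_j$ is queried, $h_j$ is known on a subspace $D$ with $D,\,h_jD\le R_{j-1}$. If $v_{j-1}\in D$, then $R_j=R_{j-1}$ and we put $\xi=0$. Otherwise write $v_{j-1}\in D+\pi^\delta y$ with $y\in L$ and $\dep(y,D)=0$. Then $R_j=R_{j-1}+Fh_jy$. Put $\xi=\dep(h_jy,R_{j-1}+Fu)$. In both cases \eqref{swap} gives
$$\dep(u,R_j)\le\dep(u,R_{j-1})+\xi.$$

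{\it Step 2. The trajectory of $u$.} Put $T_j=R_\ell+\langle u_0,\dots,u_{j-1}\rangle$ for $0\le j<\ell$, and
$$T_\ell=R_\ell+\langle u_0,\dots,u_{\ell-1}\rangle+U+FPv_\ell.$$
Just before $u_j$ is queried, $h_j$ is known on a subspace $D$ with $h_jD\le T_j$. We also have $D\le T_{j-1}$. Indeed, $u_{j-1}$ could enter the spanning set of $D$ only if the $(j-1)$-st letter were the inverse of the $j$-th, and $w$ is reduced. Write $u_{j-1}\in D+\pi^\delta y$ with $y\in L$ and $\dep(y,D)=0$. Then $\delta\le\dep(u_{j-1},T_{j-1})$. Putting $\xi=\dep(h_jy,T_j)$, we obtain
$$\dep(u_j,T_j)=\delta+\xi\le\dep(u_{j-1},T_{j-1})+\xi.$$

{\it Step 3.} In every query $\dim D\le d+2\ell$. The subspace in the definition of $\xi$ is known before the query and has dimension at most $2d+2\ell+2$. So Lemma \ref{fresh} gives the conditional bound $\Prob(\xi\ge k)\le Cq^{-kn/2}$. In particular, all the depths of $u$ and the $u_j$ used above are finite almost surely.

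Since $\dep(u,R_0)=0$ and $T_0=R_\ell$, the depth $\dep(u_\ell,T_\ell)$ is at most the sum of the $2\ell$ variables $\xi$. The event in the statement implies that this depth is at least $k$. Now apply \eqref{moment}.
\end{proof}

\begin{theorem}\label{large}
Let $G$ be classical and $n\ge24\ell$. Then
$$\nu_w(S_X)\le Cq^{-n\phi(X)/(384\ell)}\qquad\text{for all }X\in\g.$$
Consequently $|\widehat\nu_w(\chi)|\le C\chi(1)^{-1/(384\ell)}$ for all $\chi\in\Irr(G)$, and $\nu_w^{*t}$ has a continuous density for $t>768\ell$.
\end{theorem}
\begin{proof}
Put $m=\lfloor n/(24\ell)\rfloor$, so that $m\ge n/(48\ell)$. We carry out rounds $i=0,\dots,m-1$, stopping as soon as $\sigma_{4\ell i+1}\le0$. At the start of round $i$, all the $D_h$ lie in a known subspace $W$ of dimension $d\le4\ell i$. Then $d<n/6$ and $3d+4\ell+3\le12\ell m\le n/2$.

Choose $v$, $u$ and $P$ for this $W$ by Lemma \ref{test}, and make the queries of Lemma \ref{traj}. Since $\sigma_{d+1}\ge\sigma_{4\ell i+1}$, the conditional probability that \eqref{eqtest} holds is at most $Cq^{-n\sigma_{4\ell i+1}/8}$. If $x\in S_X$, then \eqref{eqtest} holds in every round. By \eqref{avg},
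$$\nu_w(S_X)\le C\prod_{i=0}^{m-1}q^{-n\sigma^+_{4\ell i+1}/8}\le Cq^{-m\phi(X)/8}\le Cq^{-n\phi(X)/(384\ell)}.$$
The other assertions follow from Proposition \ref{key}, Corollary \ref{sum} and Lemma \ref{count}.
\end{proof}

\section{A bound depending on the dimension}\label{bounded}
\begin{lemma}\label{poly}
Let $f\ne0$ be a polynomial over $F$ in $N$ variables, of degree at most $d$ in each of them, and let $\|f\|$ be the largest absolute value of a coefficient. If $0<\beta<1/d$, then $\int_{O^N}|f|^{-\beta}\le B\|f\|^{-\beta}$, where $B$ depends only on $N$, $d$, $\beta$ and $q$.
\end{lemma}
\begin{proof}
Let $N=1$. Factoring $f$ over an algebraic closure gives $|f(z)|\ge\|f\|\prod_i|z-z_i|$ on $O$. Here $z_i\in O$ is a point closest to the $i$-th integral root of $f$. The claim follows from H\"older's inequality, since $\int_O|z|^{-d\beta}<\infty$. For $N>1$, integrate first over the last variable, and apply induction to a coefficient of $f$ with respect to that variable whose norm is $\|f\|$.
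\end{proof}

\begin{proposition}\label{small}
Let $\bG$ be split and almost simple. Let $\nu$ be either $\nu_w$, or the invariant probability measure on the conjugacy class of a non-central element $g\in G$; in the second case put $\ell=2$. Then
$$\nu(S_X)\le C\max(1,\|X\|)^{-1/(14\ell)}\qquad\text{for all }X\in\g.$$
In particular, $\nu_w^{*t}$ has a continuous density for $t>14\,\ell\dim\bG$.
\end{proposition}
\begin{proof}
Let $\|X\|=q^m\ge1$ and $Z=\pi^mX$. Taking $j=\max(j_0,\lceil m/2\rceil)$ in the definition of $S_X$, we get
$$\|\Ad(x)Z-Z\|\le Cq^{-m/2}\qquad\text{for }x\in S_X.$$
Write $x=w(g_1,\dots,g_r)$, respectively $x=g_1gg_1^{-1}$ with $r=1$. The function $\Ad(x)Z-Z$ does not vanish identically on $\bG^r$. In the first case this is because word maps are dominant \cite{Bo}. In the second it is because the conjugates of $g$ generate $\bG$.

Parametrize a small neighbourhood of $1$ in $G$ by the big cell, using one coordinate for each root subgroup and one for each simple coroot. Finitely many translates of these charts cover $G^r$, and in each of them the Haar measure is bounded by a multiple of the Lebesgue measure. In the adjoint representation, a root element and its inverse are polynomials of degree at most $3$ in their coordinate. A coroot acts with exponents between $-3$ and $3$.

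After multiplication by a unit and an affine change of each coordinate, the entries of $\Ad(x)Z-Z$ are therefore polynomials on some $O^N$, of degree at most $6\ell$ in each variable. Their coefficients depend linearly on $Z$, and they are not all zero, because the charts are Zariski dense. As $Z$ ranges over a compact set, the largest coefficient is bounded away from zero. Lemma \ref{poly} with $\beta=1/(7\ell)$ now gives $\nu(S_X)\le Cq^{-m/(14\ell)}$.

At most $Cq^{m\dim\bG}$ elements of $\mathcal X$ have norm at most $q^m$. So the last assertion follows from Corollary \ref{sum}.
\end{proof}

\section{Values of characters}\label{pointwise}
\begin{proof}[Proof of Theorem \ref{values}]
After conjugation we may assume that $G\le\SL_n(O)$. Put $s=\supp(g)$; we may assume that $s\ge1$. Let $\nu$ be the law of $x=hgh^{-1}$, with $h$ Haar distributed in $G$. Then $\widehat\nu(\chi)=\chi(g)/\chi(1)$.

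If $\chi$ lies over $X$, then $\chi(1)\le C\max(1,\|X\|)^{n^2/2}$. So Propositions \ref{key} and \ref{small} give $|\widehat\nu(\chi)|\le C\chi(1)^{-1/(14n^2)}$, which settles the case $n<200$. Now let $n\ge200$. By Proposition \ref{key} and Lemma \ref{count} it is enough to prove that
\begin{equation}\label{goal}
\nu(S_X)\le Cq^{-s\phi(X)/80000}.
\end{equation}

{\it Case 1. $s\le n/20$.} The scalar $\lambda$ for which $g-\lambda$ has rank $s$ is unique, so it lies in $F$, and hence in $O$. Put $I=(g-\lambda)V$ and $m=\lfloor n/20\rfloor$.

Starting from $W_0=0$, use Lemma \ref{test} to choose $v_i$, $u_i$ and $P_i$ for $W_i$, and put $W_{i+1}=W_i+\langle v_i,u_i\rangle$. We do this for those $i<m$ with $\sigma_{2i+1}\ge1$. These data do not depend on $h$. The vectors $v_i,u_i$ form a basis of $W\cap L$, where $W$ is the last of the subspaces $W_i$. Put $U=U_{2m}$ and $k_i=\frac12\sigma_{2i+1}-2j_0$.

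First query $h$ on a basis $y_1,\dots,y_s$ of $I\cap L$, and put
$$\Delta=\sum_{a=1}^s\dep\bigl(hy_a,\ U+W+\langle hy_1,\dots,hy_{a-1}\rangle\bigr).$$
By Lemma \ref{fresh} and \eqref{moment}, $\mathbb E\,q^{n\Delta/4}\le C$. The valuation of $hy_1\wedge\dots\wedge hy_s$ is at most $\Delta$ both modulo $U$ and modulo $W$. This has two consequences.
\begin{itemize}
\item The map $h(g-\lambda)\colon L\to L/(U\cap L)$ has rank $s$, and the valuations of its non-zero elementary divisors add up to at most $\Delta+C$.
\item The numbers $\delta_i=\dep(u_i,hI+W_i+Fv_i)$ add up to at most $\Delta$. This follows by computing the valuation of the wedge product of all the $hy_a$, $v_i$ and $u_i$ in two different orders.
\end{itemize}

Next query $h^{-1}v_0,h^{-1}u_0,h^{-1}v_1,h^{-1}u_1,\dots$ in this order. Since $x=\lambda+h(g-\lambda)h^{-1}$ and $h$ is known on $I$, the vector $xv_i$ is known before $h^{-1}u_i$ is queried. By Lemma \ref{fresh}(2), $h^{-1}u_i$ is a known vector plus $\pi^{\delta_i}y$, where $y$ has conditional density at most $C$ on $L$. The $i$-th condition \eqref{eqtest} forces $\pi^{\delta_i}h(g-\lambda)y$ to lie in a known coset of $U+\pi^{k_i}L$. This has conditional probability at most $Cq^{\Delta-s(k_i-\delta_i)}$.

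We multiply these bounds and use $m+s\le n/4$, $m\ge n/40$ and \eqref{avg}. This gives
$$\nu(S_X)\le C\,\mathbb E\,q^{(m+s)\Delta}\prod_{i=0}^{m-1}q^{-s\sigma^+_{2i+1}/2}\le Cq^{-s\phi(X)/80}.$$

{\it Case 2. $s>n/20$.} Put $m=\lfloor n/200\rfloor\ge n/400$. We carry out rounds $i=0,\dots,m-1$, stopping as soon as $\sigma_{4i+1}\le0$. At the start of round $i$, $h^{-1}$ is known on a subspace $W$ of dimension $d\le4i$. Choose $v$, $u$ and $P$ for $W$ by Lemma \ref{test}, and query $z=h^{-1}v$ and then $y=h^{-1}u$. Given the past and $z$, the vector $y$ has density at most $C$ on $L$. Put
$$D_0=h^{-1}W+\langle z,gz\rangle,\qquad D_1=D_0+Fy,\qquad\xi=\dep(gy,D_1).$$

Suppose that $\xi\ge2k$. Then $y\wedge gy$ has valuation at least $2k$ modulo $D_0$. So $(\alpha+\beta g)y\in D_0+\pi^kL$ for some primitive pair $(\alpha,\beta)\in O^2$. Up to units and modulo $\pi^k$ there are at most $2q^k$ such pairs. Each matrix $\alpha+\beta g$ has rank at least $s$. By compactness, its image in $L/(D_0\cap L+\pi^kL)$ has at least $C^{-1}q^{k(s-\dim D_0)}$ elements. As $\dim D_0\le4m-2$ and $4m\le n/50$, we obtain
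$$\Prob(\xi\ge2k)\le Cq^{-k(s-4m)}\le Cq^{-3kn/100}.$$

Now query $xv=h(gz)$, so that $h$ is known on $D_1$, and finally $xu=h(gy)$. Write $gy\in D_1+\pi^\xi y'$ with $\dep(y',D_1)=0$, and put $R=hD_1+U_d+FPxv$. Then $\dep(xu,R)=\xi+\dep(hy',R)$. Lemma \ref{fresh}(1) applies to the second summand, because $\dim D_1+\dim R+1\le12m\le n/2$.

By \eqref{moment}, condition \eqref{eqtest} holds with conditional probability at most $Cq^{-n\sigma_{4i+1}/200}$. The round increases $\dim W$ by at most $4$. So \eqref{avg} gives
$$\nu(S_X)\le Cq^{-m\phi(X)/200}\le Cq^{-n\phi(X)/80000},$$
and \eqref{goal} follows.
\end{proof}

\section{The general case}\label{general}
A Schwartz measure on a $p$-adic manifold is a compactly supported measure with locally constant density. We use the following criterion.

\begin{theorem}[{\cite[Theorem 3.4]{AA}}]\label{crit}
Let $\varphi\colon\mathbf X\to\mathbf Y$ be a morphism of smooth varieties over a finitely generated field $K$ of characteristic zero.

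1. If $\varphi$ is {\rm(FRS)}, then for every non-archimedean local field $F\supseteq K$, the push-forward of any Schwartz measure on $\mathbf X(F)$ has a continuous density.

2. Let $x\in\mathbf X(K)$. Suppose that every finite extension of $K$ embeds in a non-archimedean local field $F$ with the following property: some non-negative Schwartz measure on $\mathbf X(F)$, not vanishing at $x$, has a push-forward with continuous density. Then $\varphi$ is {\rm(FRS)} in a neighbourhood of $x$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
The property (FRS) is unaffected by extension of the ground field and is preserved by products. It is also local for the \'etale topology on source and target, so it is unaffected by isogenies of $\bG$. We may therefore assume that $\bG\le\GL_n$ is split, almost simple and defined over $\mathbb Q$. In the classical types we take $\SL_n$, or the symplectic or special orthogonal group of a form with anti-diagonal Gram matrix whose non-zero entries are $\pm1$.

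Suppose that either $t>14\,\ell\dim\bG$, or $\bG$ is classical with $n\ge24\ell$ and $t>768\ell$. Let $x$ be a point of $\bG^{rt}$ over a number field $K$, and let $K'$ be a finite extension of $K$. Choose a completion $F$ of $K'$, of odd residue characteristic, such that all components of $x$ lie in $G=\bG(F)\cap\GL_n(O)$. The Haar measure of $G^{rt}$ is a Schwartz measure that does not vanish at $x$. Its push-forward under $w^{*t}$ is $\nu_w^{*t}$, which has a continuous density by Proposition \ref{small} or Theorem \ref{large}. By Theorem \ref{crit}(2), $w^{*t}$ is (FRS) near every closed point, and hence everywhere.

This proves cases 2 and 3, since a simple group of rank at least $24\ell$ is classical with $n\ge24\ell$. In case 1 it remains to consider the exceptional groups and the classical groups with $n<24\ell$. For these, $\dim\bG\le576\,\ell^2$, so $14\,\ell\dim\bG<10^4\ell^3$.
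\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
In the $p$-adic case, $\bG$ is defined over a finitely generated subfield of $F$. So the density of $\nu_w^{*t}$ is continuous by Theorem \ref{main} and Theorem \ref{crit}(1). For compact Lie groups we use Reiser's real analogue of Theorem \ref{crit}(1): an (FRS) morphism of smooth real varieties sends smooth compactly supported measures to measures with continuous density \cite{Re}. In both cases the density is square integrable. Hence $\sum_\chi\chi(1)^2|\widehat\nu_w(\chi)|^{2t}<\infty$, and the bound on $\widehat\nu_w(\chi)$ follows.
\end{proof}

\end{document}
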